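\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A comparison principle for Betti numbers]{A comparison principle for the expected Betti numbers of random nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological analogue of Slepian's inequality. Suppose that two smooth Gaussian fields have the same pointwise law of value and gradient, and that one covariance dominates the other. Then the excursion sets of the more correlated field have expected Betti numbers at least as large, in every degree. On a ball or a sphere the same holds for the nodal sets. The inequality is exact in finite volume, needs no decay of correlations, and includes the percolating components. In particular, the Nazarov--Sodin constant is monotone in the covariance. In dimension $d\ge3$ we deduce that, among the invariant Gaussian ensembles of a given even degree, the richest topology is produced by a spherical harmonic plus a random constant. Among isotropic band-limited fields, the Nazarov--Sodin constant is maximised by Berry's random wave plus a random constant, and not by Berry's wave itself.
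\end{abstract}

\maketitle

\section{Introduction}

\subsection{Comparing Betti numbers: Euclidean case}

The expected volume and Euler characteristic of the nodal set of a stationary Gaussian field are explicit functions of the second derivatives of its covariance at the origin. The Betti numbers are not local, and no such formula is available for them. This paper shows that, once those second derivatives are fixed, their dependence on the covariance is \emph{monotone}. Throughout, $d\ge2$, and $b_i(\cdot)$ is the $i$'th Betti number over an arbitrary fixed field.

\begin{definition}[Regular fields]
A centred stationary Gaussian field $F:\R^d\to\R$ of unit variance, with covariance
\[
r_F(x)=\E[F(0)F(x)]=\int_{\R^d}e^{i\langle x,\omega\rangle}\,d\rho_F(\omega),
\]
is \emph{regular} if $\rho_F$ has a finite moment of some order greater than $6$ and is not supported in a linear hyperplane.
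\end{definition}

These are the axioms $(\rho2)$ and $(\rho3)$ of \cite{Wi}. They make $F$ a.s.\ $C^3$ and $\nabla F(x)$ non-degenerate. Ergodicity is not assumed. Let $B(R)$ be the closed centred ball of radius $R$, and put
\[
\beta_{F;i}(R,\ell):=\E\big[b_i\big(F^{-1}(\ell)\cap B(R)\big)\big].
\]
This quantity accounts for the whole level set, including the pieces of the percolating components. Let $\mathcal N_F(R)$ be the number of components of $F^{-1}(0)$ contained in the interior of $B(R)$. The \emph{Nazarov--Sodin constant} is the limit
\[
c_{NS}(F):=\lim_{R\to\infty}\frac{\E[\mathcal N_F(R)]}{\vol B(R)},
\]
which exists for every regular field; see \cite{NS,KW} and \cite[Theorem 1.2a]{Wi}.

\begin{theorem}\label{thm:Euclid}
Let $F_0$ and $F_1$ be regular fields such that
\begin{equation}\label{eq:hyp}
\nabla^2r_{F_0}(0)=\nabla^2r_{F_1}(0)\qquad\text{and}\qquad r_{F_0}\le r_{F_1}\ \text{ on }\R^d .
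\end{equation}
Then, for all $i\ge0$, $R>0$ and $\ell\in\R$,
\[
\beta_{F_0;i}(R,\ell)\le\beta_{F_1;i}(R,\ell).
\]
Moreover, $c_{NS}(F_0)\le c_{NS}(F_1)$.
\end{theorem}

For example, Jensen's inequality shows that the Bargmann--Fock field, with covariance $e^{-\|x\|^2/2}$, minimises every expected Betti number among the regular fields with covariance $\int e^{-t\|x\|^2/2}d\nu(t)$, where $\nu$ is a probability measure on $[0,\infty)$ of mean $1$. Along the Cauchy family $(1+\|x\|^2/2\alpha)^{-\alpha}$ all the expected Betti numbers are non-increasing in $\alpha$. The first condition in \eqref{eq:hyp} cannot be dropped: stretching the Bargmann--Fock field raises its covariance and lowers $c_{NS}$.

Our main application is to extremal problems. Let $W$ be Berry's random wave, whose spectral measure is uniform on the unit sphere. Let $\zeta$ be an independent standard Gaussian variable, and set
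\[
W_s:=\sqrt s\,W+\sqrt{1-s}\,\zeta,\qquad 0<s\le1 .
\]

\begin{theorem}\label{thm:max}
Let $d\ge3$, and let $\mathcal I$ be the class of regular isotropic fields on $\R^d$ with spectral measure supported in $B(1)$.
\begin{enumerate}[a.]
\item If $F\in\mathcal I$ and $s=\int\|\omega\|^2d\rho_F(\omega)$, then $\beta_{F;i}(R,\ell)\le\beta_{W_s;i}(R,\ell)$ for all $i$, $R$ and $\ell$, and $c_{NS}(F)\le c_{NS}(W_s)$.
\item There exists $0<s_*<1$ such that
\[
\max_{F\in\mathcal I}c_{NS}(F)=c_{NS}(W_{s_*})>c_{NS}(W).
\]
\end{enumerate}
\end{theorem}

Comparing a field with its own dilates constrains the way the Betti numbers vary with the level.

\begin{corollary}\label{cor:Hermite}
Let $F$ be a regular isotropic field on $\R^d$, $d\ge3$, and let $\overline\beta_i(\ell)$ be the upper limit of $\beta_{F;i}(R,\ell)/\vol B(R)$ as $R\to\infty$ through the rationals. Then, in the sense of distributions,
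\begin{equation}\label{eq:Hermite}
\overline\beta_i''+\ell\,\overline\beta_i'+d\,\overline\beta_i\ge0 .
\end{equation}
\end{corollary}

The Euler characteristic density of $\{F\le\ell\}$ is a multiple of the $(d-1)$'th derivative of $e^{-\ell^2/2}$ \cite{AT}, and so it satisfies \eqref{eq:Hermite} with equality.

\subsection{Motivation and background}

For the Kostlan ensemble, Gayet and Welschinger \cite{GW1,GW2} determined the order of growth of all the expected Betti numbers. Nazarov and Sodin \cite{NS} proved an asymptotic law for the number of components of very general Gaussian ensembles. Sarnak and Wigman \cite{SW} refined it by topological type, and Wigman \cite{Wi} extended it to the Betti numbers of the components contained in a large ball. The last work also explains why the percolating components, which it leaves out, are likely to contribute to the leading order.

The constants in these laws come from ergodic or superadditive arguments, which say little about how they vary from one field to another. Kurlberg and Wigman \cite{KW} proved that, in the plane, $c_{NS}$ is a continuous and non-constant function on the spectral measures supported in the unit disc. They suggested that a maximiser has to be monochromatic, and conjectured that it is Berry's wave \cite[\S2.2]{KW}. Theorem~\ref{thm:max} treats the isotropic version of this problem in every dimension $d\ge3$. The intermediate frequencies can indeed be discarded, but the zero frequency cannot.

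The same question arises in random real algebraic geometry. Kostlan \cite{Ko} classified the orthogonally invariant Gaussian ensembles of homogeneous polynomials of degree $n$. Up to a scalar, they form a family with $\lfloor n/2\rfloor$ parameters. Lerario and Lundberg \cite{LL}, and Fyodorov, Lerario and Lundberg \cite{FLL}, found the order of growth of the number of components for many of them. These estimates hold up to constant factors, so they do not rank ensembles with the same order of growth.

\subsection{Comparing Betti numbers on compact manifolds}

Let $\M$ be a compact smooth $d$-manifold, with or without boundary.

\begin{definition}[The order $\preceq$]\label{def:order}
Let $f_0,f_1:\M\to\R$ be a.s.\ $C^2$ Gaussian fields, not necessarily centred, with covariance kernels $K_0$ and $K_1$. We write $f_0\preceq f_1$ if
\begin{enumerate}
\item for every $x\in\M$, the vectors $(f_0(x),df_0(x))$ and $(f_1(x),df_1(x))$ have the same non-degenerate law;
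\item $K_0(x,y)\le K_1(x,y)$ for all $x,y\in\M$.
\end{enumerate}
\end{definition}

The comparison holds not only for the Betti numbers, but also for the alternating sums of the strong Morse inequalities,
\[
\chi_i(X):=b_i(X)-b_{i-1}(X)+\dots+(-1)^ib_0(X).
\]
The following is the principal result of the paper.

\begin{theorem}\label{thm:main}
Suppose that $f_0\preceq f_1$, and let $i\ge0$. Then all the expectations below are finite.
\begin{enumerate}[a.]
\item We have $\E[\chi_i(\{f_0\le0\})]\le\E[\chi_i(\{f_1\le0\})]$, and consequently
\[
\E[b_i(\{f_0\le0\})]\le\E[b_i(\{f_1\le0\})].
\]
\item If $\M$ is a closed ball or a sphere, then
\[
\E[b_i(f_0^{-1}(0))]\le\E[b_i(f_1^{-1}(0))].
\]
\end{enumerate}
\end{theorem}

Since $\chi_{d+1}=-\chi_d$, part a contains the equality of the expected Euler characteristics, familiar from the Gaussian kinematic formula \cite{AT}.

We now return to the invariant ensembles, viewed as fields on the unit sphere $\Sc^d\subseteq\R^{d+1}$. Let $Y_n$ be the Gaussian spherical harmonic of degree $n$ and unit variance, independent of $\zeta$, and let $\lambda_n=n(n+d-1)$ be its eigenvalue. Let $P_n$ be the Kostlan polynomial, with covariance $\langle x,y\rangle^n$.

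\begin{theorem}\label{thm:sphere}
Let $n\ge2$ be even, and let $i\ge0$.
\begin{enumerate}[a.]
\item Let $d\ge3$, and let $f$ be a centred $O(d+1)$-invariant Gaussian homogeneous polynomial of degree $n$, restricted to $\Sc^d$. Assume that $f$ has unit variance and is not a.s.\ constant. Then $s:=\E[\|\nabla f(x)\|^2]/\lambda_n$ lies in $(0,1]$, and
\[
\E[b_i(f^{-1}(0))]\le\E\big[b_i\big(\{\sqrt s\,Y_n+\sqrt{1-s}\,\zeta=0\}\big)\big]\le\sup_{\ell\in\R}\E[b_i(Y_n^{-1}(\ell))].
\]
\item Let $d\ge2$, and let $f$ be the centred Gaussian field on $\Sc^d$ whose covariance is a finite sum $\sum_ja_j\langle x,y\rangle^{2j}$, with $a_j\ge0$, $\sum a_j=1$ and $\sum2ja_j=n$. Then
\[
\E[b_i(P_n^{-1}(0))]\le\E[b_i(f^{-1}(0))].
\]
\end{enumerate}
\end{theorem}

The field $\sqrt s\,Y_n+\sqrt{1-s}\,\zeta$ is itself an invariant ensemble of degree $n$, and $s$ determines the expected nodal volume. So, among the invariant ensembles of a given even degree and a given expected nodal volume, a single explicit one maximises all the expected Betti numbers at once.

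\section{Outline of the proofs and discussion}

\subsection{Outline of the proofs of the main results}

Slepian's inequality \cite{Sl}, in the form given by Kahane \cite{Ka}, says that $\E[\Phi(X)]$ increases with the off-diagonal covariances of a Gaussian vector $X$ if the mixed second derivatives of $\Phi$ are non-negative. We take for $X$ the values of the field at the vertices of a triangulation of mesh $h$. We take for $\Phi$ a smoothed version of $\chi_i$ of the subcomplex on which the field is negative.

Up to a count of simplices, $\chi_i$ is minus the rank of a boundary matrix, and rank is submodular. This gives the mixed derivative the right sign at every pair of \emph{non-adjacent} vertices, whatever the topology between them. That is why the percolating components need no separate treatment.

At adjacent vertices the sign can be wrong. However, the mixed derivative there vanishes unless the field is close to a critical zero, and the first condition of Definition~\ref{def:order} makes the two covariances differ by only $O(h^3)$. These two facts show that the adjacent pairs contribute $O(h^{1/2})$ in total.

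The upper bounds in Theorems~\ref{thm:max} and~\ref{thm:sphere} then reduce to pointwise inequalities for Bessel functions and Gegenbauer polynomials. The strict inequality in Theorem~\ref{thm:max}b needs another argument. We use the Helmholtz equation to show that, for Berry's wave, saddles which merge two components are more frequent at level $-v$ than at level $v>0$.

\subsection{Discussion}

Several ingredients have precedents. Supermodularity of the number of clusters underlies the FKG inequality for the random-cluster model, and its homological version is used for the same purpose by Hiraoka and Shirai \cite{HS} and by Duncan and Schweinhart \cite{DS}. Gaussian interpolation has been applied to the topology of smooth fields by Rivera and Vanneuville \cite{RV}, who also discretise, and in the covariance formulae of \cite{BMR,BMM2}. Its role there is to estimate correlations. The monotone coupling of the fields conditioned on a saddle, used in \S\ref{sec:Berry}, is due in the plane to Beliaev, McAuley and Muirhead \cite{BMM1}. The Sturm comparison in \S\ref{sec:sphere} is a classical argument of Makai \cite{Ma}. We know of no earlier comparison theorem for the expected Betti numbers of two different fields.

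Some questions remain open. We do not evaluate any of the constants, or $s_*$, and we do not prove that the maximisers are unique. The method compares the total Betti numbers, and does not isolate the share of the percolating components. Finally, although Theorems~\ref{thm:Euclid} and~\ref{thm:main} hold for $d=2$, our proof of Theorem~\ref{thm:max}a does not, because $(1-J_0(r))/r^2$ is not monotone.

\section{Proof of Theorem \ref{thm:main}}

Fix $i\ge0$. In this section $C$ denotes a constant that may depend on $\M$, on the auxiliary choices made below, and on the laws of $f_0$ and $f_1$. It does not depend on $h$ or on the sample. Take $f_0$ and $f_1$ independent, let $m$ be their common mean, and set
\[
f_t:=m+\sqrt{1-t}\,(f_0-m)+\sqrt t\,(f_1-m),\qquad0\le t\le1 .
\]
The law of $(f_t(x),df_t(x))$ does not depend on $t$. By Fernique's theorem, $\sup_t\|f_t\|_{C^2}$ has finite moments of all orders.

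\subsection{Auxiliary lemmas}

Fix a smooth triangulation of $\M$ \cite[Theorem 10.6]{Mu}, and order its vertices. The order identifies each $d$-simplex with $\{1\ge t_1\ge\dots\ge t_d\ge0\}$. For $h=2^{-k}$, cut each of them by the hyperplanes $t_p\in h\Z$ and $t_p-t_q\in h\Z$. The result is the edgewise subdivision $T_h$ \cite{EG}, a triangulation of $\M$ which refines $T_{2h}$. In these coordinates, each $d$-simplex of $T_h$ is a translate of one of $d!$ fixed simplices, scaled by $h$.

Let $V_h$ be the vertex set of $T_h$. It has $O(h^{-d})$ elements, each lying in at most $C$ simplices. Suppose that $f\in C^2(\M)$, that $a\ge\|f\|_{C^2}$, and that $g$ is piecewise linear on $T_h$ with $|g-f|\le ah^2$ on $V_h$. Comparing $g$ on each simplex with a first order Taylor polynomial of $f$ gives
\begin{equation}\label{eq:PL}
|g-f|\le Cah^2\ \text{ everywhere},\qquad\|dg-df\|\le Cah\ \text{ almost everywhere}.
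\end{equation}

Let $f^h$ be the piecewise linear interpolant of $f$ on $T_h$. From now on
\[
a=a(f):=C_*(1+\|f\|_{C^2}),
\]
where $C_*\ge1$ is so large that $|f^h-f|\le ah^2/4$ on $\M$ for all $h$. A piecewise linear function $g$ on $T_h$ is called \emph{close to $f$} if $|g-f|\le ah^2$ on $V_h$. Both $f^h$ and $f^{2h}$ are close to $f$.

For $A\subseteq V_h$, let $T_h[A]$ consist of the simplices with all their vertices in $A$, and write $\chi_i(A):=\chi_i(T_h[A])$. If $g$ is piecewise linear, then $\{g\le0\}$ deformation retracts onto $T_h[A]$, where $A=\{x\in V_h:g(x)\le0\}$.

Fix a finite atlas of $\M$, with values in the half-space $\{y_d\ge0\}$ and with transition maps having bounded derivatives. For small $h$ we may assign to each $x\in V_h$ a chart containing
\[
U_x:=\{y:\ \|y-x\|\le C_0h,\ y_d\ge0\}.
\]
Here $C_0$ is so large that the simplices containing $x$ lie in $\{\|y-x\|<C_0h\}$. If $U_x$ meets $\{y_d=0\}$, which happens for $O(h^{1-d})$ vertices, let $D_xf$ be the vector of the first $d-1$ partial derivatives of $f$ at $x$. Otherwise let $D_xf$ be the full gradient. We say that $x$ is \emph{bad for $f$} if
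\[
|f(x)|\le ah^2\qquad\text{and}\qquad\|D_xf\|\le C_1ah,
\]
where $C_1$ is chosen in the next proof. Let $N_h(f)$ be the number of bad vertices.

\begin{lemma}[Changing one vertex]\label{lem:vertex}
Let $g$ and $g'$ be close to $f$. If they agree at all the vertices other than $x$, then
\[
|\chi_i(\{g\le0\})-\chi_i(\{g'\le0\})|\le C\cdot\one_{\{x\text{ is bad for }f\}} .
\]
In general, the left-hand side is at most $CN_h(f)$.
\end{lemma}

\begin{proof}
The second claim follows from the first by changing the vertex values one at a time. For the first, note that the two subcomplexes differ by at most $C$ simplices, and that adding a simplex changes one Betti number by one. It remains to show that nothing changes when $x$ is not bad.

If $|f(x)|>ah^2$, then $g(x)$ and $g'(x)$ have the sign of $f(x)$, so the subcomplexes coincide.

Otherwise $\|D_xf\|>C_1ah$. Let $e\in\R^d$ be the unit vector in the direction of $D_xf$, with last coordinate zero if $U_x$ meets $\{y_d=0\}$. By \eqref{eq:PL}, both $\partial_eg$ and $\partial_eg'$ are at least $(C_1-C)ah$ almost everywhere on $U_x$, with $C$ independent of $C_1$. Choose $C_1=C+1$. By Fubini's theorem and continuity, the Lipschitz functions $g$ and $g'$ increase at rate at least $ah$ along every chord of $U_x$ parallel to $e$.

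The endpoints of such a chord lie on $\{\|y-x\|=C_0h\}$, where $g=g'$. Hence for each $y\in U_x$ there is a unique point $\Psi(y)$ on the same chord with $g'(\Psi(y))=g(y)$. The map $\Psi$ is a bijection of the compact set $U_x$ with closed graph, so it is a homeomorphism. It fixes the endpoints of the chords. Extended by the identity, it is a homeomorphism of $\M$ taking $\{g\le0\}$ onto $\{g'\le0\}$.
\end{proof}

\begin{lemma}[Bad vertices are rare]\label{lem:rare}
Uniformly in $t\in[0,1]$, we have $\E[N_h(f_t)]\le Ch^{3/2}$.
\end{lemma}

\begin{proof}
Let $\eta=1/(2d+2)$. The event $\{a(f_t)>h^{-\eta}\}$ has probability $O(h^{d+2})$, so it contributes $O(h^2)$. Let $p\in\{d-1,d\}$ be the number of entries of $D_xf_t$. Outside this event, $x$ can be bad only if $(f_t(x),D_xf_t)$ lies in a fixed set of volume at most
\[
Ch^{2-\eta}h^{(1-\eta)p}\le Ch^{p+3/2}.
\]
By non-degeneracy and compactness, this Gaussian vector has a uniformly bounded density. There are $O(h^{-p})$ vertices with a given value of $p$, and the lemma follows.
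\end{proof}

\begin{lemma}[Approximation in mean]\label{lem:approx}
For $f\in\{f_0,f_1\}$,
\[
\E\big[|\chi_i(\{f^h\le0\})-\chi_i(\{f\le0\})|\big]\le Ch^{3/2}.
\]
In particular, $\chi_i(\{f\le0\})$ is integrable.
\end{lemma}

\begin{proof}
By Bulinskaya's lemma \cite[Proposition 6.11]{AW}, zero is a.s.\ a regular value of both $f$ and $f|_{\partial\M}$. A partition of unity then gives numbers $c,\delta>0$ and a smooth vector field $\xi$, tangent to $\partial\M$, such that $df(\xi)\ge c$ on $\{|f|\le\delta\}$. By \eqref{eq:PL}, for all small $h$ we have $|f^h-f|<\delta$, and $f^h$ is strictly increasing along the flow lines of $\xi$ in $\{|f|\le\delta\}$. Both $\{f^h\le0\}$ and $\{f\le0\}$ then deformation retract onto $\{f\le-\delta\}$.

So a.s.\ $\chi_i(\{f^h\le0\})=\chi_i(\{f\le0\})$ for all sufficiently small $h$. By Lemmas~\ref{lem:vertex} and~\ref{lem:rare},
\[
\E\big[|\chi_i(\{f^{2h}\le0\})-\chi_i(\{f^h\le0\})|\big]\le Ch^{3/2}.
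\]
Summing this over the dyadic scales gives the claim.
\end{proof}

\begin{lemma}[Supermodularity]\label{lem:super}
Let $x\ne y$ be vertices that are not joined by an edge, and let $A\subseteq V_h\setminus\{x,y\}$. Then
\[
\Delta_{xy}(A):=\chi_i(A\cup\{x,y\})-\chi_i(A\cup\{x\})-\chi_i(A\cup\{y\})+\chi_i(A)\ge0 .
\]
\end{lemma}

\begin{proof}
Let $n_j(A)$ be the number of $j$-simplices of $T_h[A]$. Let $L_j(A)$ be the span of the boundaries of its $(j+1)$-simplices, inside the space of $j$-chains of $T_h$, and put $L_{-1}=0$. Since $b_j=n_j-\dim L_{j-1}-\dim L_j$, we have
\[
\chi_i(A)=\sum_{j=0}^i(-1)^{i-j}n_j(A)-\dim L_i(A).
\]
No simplex contains both $x$ and $y$. Hence $T_h[A\cup\{x\}]$ and $T_h[A\cup\{y\}]$ have union $T_h[A\cup\{x,y\}]$ and intersection $T_h[A]$. So the terms $n_j$ cancel in $\Delta_{xy}(A)$, and $L_i(A\cup\{x,y\})$ is the sum of $L_i(A\cup\{x\})$ and $L_i(A\cup\{y\})$. Therefore
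\[
\Delta_{xy}(A)=\dim\big(L_i(A\cup\{x\})\cap L_i(A\cup\{y\})\big)-\dim L_i(A)\ge0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Fix a smooth non-increasing function $\theta$, equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[1/2,\infty)$. For $v\in\R^{V_h}$ define
\[
\Phi(v):=\sum_{A\subseteq V_h}\chi_i(A)\prod_{z\in A}\theta(v_z/h^2)\prod_{z\notin A}\big(1-\theta(v_z/h^2)\big).
\]
This is the mean of $\chi_i(\mathcal A)$, where the random set $\mathcal A$ contains each vertex $z$ independently with probability $\theta(v_z/h^2)$. We denote averaging over $\mathcal A$ by $\langle\cdot\rangle$. The function $\Phi$ is smooth with bounded derivatives, and for $x\ne y$,
\begin{equation}\label{eq:mixed}
\partial_x\partial_y\Phi(v)=h^{-4}\,\theta'(v_x/h^2)\,\theta'(v_y/h^2)\,\big\langle\Delta_{xy}(\mathcal A\setminus\{x,y\})\big\rangle .
\end{equation}
By Lemma~\ref{lem:super},
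\begin{equation}\label{eq:far}
\partial_x\partial_y\Phi\ge0\qquad\text{if $x\ne y$ are not adjacent.}
\end{equation}

Now let $f\in C^2(\M)$, and write $\Phi(f)$ for $\Phi(f|_{V_h})$. Call a vertex $z$ \emph{free} if $|f(z)|\le h^2/2$. Call a set $A$ \emph{compatible} if it agrees with $\{f\le0\}$ at all the vertices that are not free. The set $\mathcal A$ is always compatible.

For a compatible $A$, let $g_A$ be the piecewise linear function that equals $f$ at the vertices that are not free, $-h^2/2$ at the free vertices in $A$, and $h^2/2$ at the other free vertices. Then $g_A$ is close to $f$, and $\chi_i(A)=\chi_i(\{g_A\le0\})$. Lemma~\ref{lem:vertex} gives
\begin{equation}\label{eq:smooth}
|\Phi(f)-\chi_i(\{f^h\le0\})|\le CN_h(f).
\end{equation}
Further, \eqref{eq:mixed} vanishes at $f$ unless both $x$ and $y$ are free. In that case the four sets appearing in $\Delta_{xy}$ are compatible, and they form two pairs that differ only at $x$. Applying Lemma~\ref{lem:vertex} to each pair, we get
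\begin{equation}\label{eq:near}
|\partial_x\partial_y\Phi(f)|\le Ch^{-4}\,\one_{\{x\text{ is bad for }f\}}\qquad\text{for all }y\ne x .
\end{equation}

Put $K=K_1-K_0$. It is non-negative and vanishes on the diagonal, so
\[
2K(x,y)=\var\big(f_0(y)-f_0(x)\big)-\var\big(f_1(y)-f_1(x)\big).
\]
If $x$ and $y$ are adjacent, then in a chart $f_j(y)-f_j(x)$ equals $df_j(x)(y-x)$ plus a remainder of $L^2$-norm $O(h^2)$. The first term has $L^2$-norm $O(h)$, and its law is the same for $j=0$ and $j=1$. Hence
\begin{equation}\label{eq:cubic}
K(x,y)\le Ch^3\qquad\text{if $x$ and $y$ are adjacent.}
\end{equation}

Gaussian integration by parts, which is also valid for degenerate vectors, gives for $0<t<1$
\[
\frac{d}{dt}\E[\Phi(f_t)]=\frac12\sum_{x\ne y}K(x,y)\,\E[\partial_x\partial_y\Phi(f_t)].
\]
By \eqref{eq:far}, the non-adjacent pairs make a non-negative contribution. Each vertex has at most $C$ neighbours. So \eqref{eq:near}, \eqref{eq:cubic} and Lemma~\ref{lem:rare} yield
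\[
\frac{d}{dt}\E[\Phi(f_t)]\ge-Ch^3\cdot h^{-4}\cdot\E[N_h(f_t)]\ge-Ch^{1/2}.
\]
We integrate over $t$, and use \eqref{eq:smooth} with Lemmas~\ref{lem:rare} and~\ref{lem:approx} at the two endpoints. This gives
\[
\E[\chi_i(\{f_1\le0\})]-\E[\chi_i(\{f_0\le0\})]\ge-Ch^{1/2}.
\]
Let $h\to0$. Since $b_0=\chi_0$ and $b_i=\chi_i+\chi_{i-1}$ for $i\ge1$, part a follows.

For part b, suppose that zero is a regular value of $f$ and of $f|_{\partial\M}$. The Mayer--Vietoris sequence of $\M=\{f\le0\}\cup\{f\ge0\}$ gives
\begin{equation}\label{eq:MV}
b_i(f^{-1}(0))=b_i(\{f\le0\})+b_i(\{f\ge0\})-\one_{\{i=0\}} .
\end{equation}
This holds for all $i$ when $\M$ is a ball, and for $i\le d-2$ when $\M$ is a sphere. On the sphere $f^{-1}(0)$ is a closed orientable $(d-1)$-manifold, so $b_{d-1}=b_0$ and the higher Betti numbers vanish. It remains to apply part a to $f_0\preceq f_1$ and to $-f_0\preceq-f_1$.
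\end{proof}

\section{Proofs of Theorem \ref{thm:Euclid}, Theorem \ref{thm:max}a and Corollary \ref{cor:Hermite}}

\subsection{Auxiliary lemmas}

\begin{lemma}[Critical points]\label{lem:crit}
Let $F$ be regular and $R\ge1$. Almost surely $\nabla F$ does not vanish on $\partial B(R)$, and the restrictions of $F$ to $B(R)$ and to $\partial B(R)$ have only non-degenerate critical points. The expected numbers of these are $O(R^d)$ and $O(R^{d-1})$ respectively. Moreover, $\beta_{F;i}(R,\ell)=O(R^d)$ uniformly in $\ell$.
\end{lemma}

\begin{proof}
The almost sure statements follow from \cite[Propositions 6.5 and 6.11]{AW}, applied to the gradients. The counts follow from the Kac--Rice formula \cite[Theorem 6.2]{AW}. Indeed, the gradients have uniformly bounded densities, and the conditional moments of the Hessians are bounded uniformly in $R\ge1$. By the Morse inequalities for manifolds with boundary, the total number of these critical points bounds the Betti numbers of $\{\pm(F-\ell)\le0\}\cap B(R)$. The last claim now follows from \eqref{eq:MV}.
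\end{proof}

\begin{lemma}[Isotropic covariances]\label{lem:Bessel}
Let $\kappa(\|x\|)$ be a continuous isotropic covariance on $\R^d$, $d\ge3$, with $\kappa(0)=1$. Then $(1-\kappa(r))/r^2$ is non-increasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Restricting to $\R^3$ and applying Bochner's theorem, we write
\[
\kappa(r)=\int\frac{\sin tr}{tr}\,d\nu(t)
\]
for a probability measure $\nu$ on $[0,\infty)$. It therefore suffices to treat $(r-\sin r)/r^3$. Its derivative is
\[
-\frac{2+\cos r}{r^4}\Big(r-\frac{3\sin r}{2+\cos r}\Big).
\]
The bracket vanishes at $0$ and has derivative $(1-\cos r)^2/(2+\cos r)^2$, so it is non-negative.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{thm:Euclid}]
The variable $F_j(x)$ is independent of $\nabla F_j(x)$, whose covariance matrix is $-\nabla^2r_{F_j}(0)$. So \eqref{eq:hyp} gives $F_0-\ell\preceq F_1-\ell$ on $B(R)$, and Theorem~\ref{thm:main}b proves the first claim. Next, for a regular field $F$,
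\[
0\le b_0(F^{-1}(0)\cap B(R))-\mathcal N_F(R)\le b_0(F^{-1}(0)\cap\partial B(R)).
\]
The right-hand side is at most the number of nodal domains of $F|_{\partial B(R)}$, and each of these contains a critical point. By Lemma~\ref{lem:crit},
\begin{equation}\label{eq:cNS}
c_{NS}(F)=\lim_{R\to\infty}\frac{\beta_{F;0}(R,0)}{\vol B(R)},
\end{equation}
and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}a]
Write $r_W(x)=\Lambda(\|x\|)$. For $F\in\mathcal I$ we have $r_F(x)=\int_{[0,1]}\Lambda(t\|x\|)\,d\nu(t)$, where $\nu$ is a probability measure with $\int t^2d\nu=s$. By Lemma~\ref{lem:Bessel}, $1-\Lambda(tr)\ge t^2(1-\Lambda(r))$ for $0\le t\le1$. Therefore
\[
r_F\le1-s+s\,r_W=r_{W_s}.
\]
Both covariances have Hessian $-(s/d)I$ at the origin, so Theorem~\ref{thm:Euclid} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Hermite}]
Let $\tau>1$ be rational, let $\zeta$ be independent of $F$, and put
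\[
F_1(x)=\tau^{-1}F(\tau x)-\sqrt{1-\tau^{-2}}\,\zeta .
\]
Its covariance is $1-\tau^{-2}(1-r_F(\tau x))$. By Lemma~\ref{lem:Bessel}, the pair $F,F_1$ satisfies \eqref{eq:hyp}. Hence
\[
\beta_{F;i}(R,\ell)\le\E\big[\beta_{F;i}\big(\tau R,\,\tau\ell+\sqrt{\tau^2-1}\,\zeta\big)\big].
\]
By the uniform bound of Lemma~\ref{lem:crit} and Fatou's lemma, $\overline\beta_i$ is bounded and
\[
\overline\beta_i(\ell)\le\tau^d\,\E\big[\overline\beta_i(\tau\ell+\sqrt{\tau^2-1}\,\zeta)\big].
\]
Integrating against a non-negative $\psi\in C_c^\infty(\R)$ and changing variables, we obtain
\[
0\le\int\overline\beta_i(v)\Big(\tau^{d-1}\,\E\Big[\psi\Big(\frac{v-\sqrt{\tau^2-1}\,\zeta}{\tau}\Big)\Big]-\psi(v)\Big)dv .
\]
As $\tau\downarrow1$, the large bracket divided by $\tau-1$ converges in $L^1(\R)$ to $\psi''-v\psi'+(d-1)\psi$. This gives \eqref{eq:Hermite}.
\end{proof}

\section{Proof of Theorem \ref{thm:max}b}\label{sec:Berry}

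Let $d\ge3$ and $R\ge1$. In this section the constants depend only on $d$. Define
\[
m_R(u):=\frac{\E[b_0(\{W\le u\}\cap B(R))]}{\vol B(R)}.
\]
By \eqref{eq:MV}, \eqref{eq:cNS} and the symmetry of $W$,
\begin{equation}\label{eq:cs}
c_{NS}(W_s)=\lim_{R\to\infty}\E[m_R(\sigma\zeta)+m_R(-\sigma\zeta)],\qquad\sigma:=\sqrt{(1-s)/s}.
\end{equation}
We will show that $m_R(u)+m_R(-u)$ grows quadratically near $u=0$.

\subsection{Merging saddles}

Almost surely the critical values of $W$ are distinct. By Bulinskaya's lemma, it suffices to check that $(\nabla W(x),\nabla W(y),W(x)-W(y))$ is non-degenerate for $x\ne y$. A linear relation between these variables gives affine functions $p$ and $q$, not both zero, with
\[
p(\omega)e^{i\langle x-y,\omega\rangle}=q(\omega)\qquad\text{for }\|\omega\|=1 .
\]
Parametrise a great circle not orthogonal to $x-y$ by $z=e^{i\phi}$. Then $p$ and $q$ become Laurent polynomials in $z$, while the exponential has an essential singularity at $z=0$. So $p$ and $q$ vanish on every such circle, and hence identically, which is a contradiction.

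Let $x$ be a non-degenerate critical point of index $1$ of a function $w$, in the interior of $B(R)$. Let $e$ be a unit eigenvector for the negative eigenvalue of the Hessian. We call $x$ a \emph{merging saddle} if, for all small $\delta>0$, the points $x\pm\delta e$ lie in different components of $\{w<w(x)\}\cap B(R)$.

As $u$ increases, $b_0(\{W\le u\}\cap B(R))$ rises by one at each local minimum and drops by one at each merging saddle. The other interior critical points leave it unchanged, and each boundary critical point changes it by at most one. Let $M(v)$ and $D(v)$ be the expected numbers of local minima and of merging saddles, per unit volume and per unit of level, at level $v$. By Lemma~\ref{lem:crit}, uniformly in $u<u'$,
\begin{equation}\label{eq:Morse}
m_R(u')-m_R(u)=\int_u^{u'}\big(M(v)-D(v)\big)\,dv+O(1/R).
\end{equation}

We compute these densities by the weighted Kac--Rice formula \cite[Theorem 6.4]{AW}. It is stated for bounded continuous weights. It extends to bounded Borel weights, since both of its sides define finite measures on $B(R)\times C^2(B(R))$.

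Let $G_x$ be $W$ conditioned on $W(x)=0$ and $\nabla W(x)=0$. If instead we condition on $W(x)=v$ and $\nabla W(x)=0$, we obtain the field
\[
G_{x,v}:=G_x+v\Lambda(\|\cdot-x\|).
\]
Its Hessian at $x$ is $H_v=\nabla^2G_x(x)-(v/d)I$. Since $\Delta W=-W$, the trace of $H_v$ is $-v$.

Let $\mathcal E_v$ be the event that $x$ is a merging saddle of $G_{x,v}$. Write $\overline\E$ for expectation combined with averaging over $x\in B(R)$. Let $\varphi(v)$ be the density of $(W(0),\nabla W(0))$ at $(v,0)$, a constant multiple of $e^{-v^2/2}$. Then
\[
D(v)=\varphi(v)\,\overline\E\big[|\det H_v|\,\one_{\mathcal E_v}\big],\qquad M(v)=\varphi(v)\,\E\big[\det H_v\,\one_{\{H_v>0\}}\big].
\]
A positive definite matrix of trace $-v$ has determinant at most $|v|^d$. Thus
\begin{equation}\label{eq:MD}
M(v)\le C|v|^d\,\one_{\{v<0\}},\qquad M(v)+D(v)\le Ce^{-v^2/4}.
\end{equation}
On $\mathcal E_v$, denote the eigenvalues of $H_v$ by $-\mu_1<0<\mu_2\le\dots\le\mu_d$, and put
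\[
g(v):=\overline\E[\mu_2\cdots\mu_d\,\one_{\mathcal E_v}].
\]

\begin{lemma}\label{lem:saddle}
For $v>0$ we have $D(-v)-D(v)\ge\frac2d\,v\,\varphi(v)\,g(v)$. Moreover, there exist $v_1,c_1>0$ such that $g\ge c_1$ on $[0,v_1]$ for all large $R$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal E_v$ holds with $v>0$, and let $-v\le v'\le v$. Then $H_{v'}=H_v+\varepsilon I$, where $\varepsilon=(v-v')/d<v$. The trace condition reads $\mu_1=v+\mu_2+\dots+\mu_d$, so
\begin{equation}\label{eq:trace}
\mu_1-\varepsilon>\mu_2+\dots+\mu_d .
\end{equation}
In particular, $H_{v'}$ is non-degenerate of index $1$, with the same negative direction as $H_v$. The set
\[
\{G_{x,v}<v\}=\{G_x<v(1-\Lambda(\|\cdot-x\|))\}
\]
increases with $v$, because $\Lambda\le1$. Points separated in it remain separated in any smaller set that contains them. Hence $\mathcal E_{v'}$ holds. The positive eigenvalues of $H_{v'}$ are at least those of $H_v$, so $g$ is non-increasing on $[0,\infty)$.

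Now take $v'=-v$, so that $\varepsilon=2v/d$. By \eqref{eq:trace},
\[
(\mu_1-\varepsilon)(\mu_2+\varepsilon)\ge\mu_1\mu_2,\qquad\mu_3+\varepsilon\ge\mu_3(1+\varepsilon/\mu_1).
\]
The second inequality is where we use $d\ge3$. Multiplying them, we find that on $\mathcal E_v$
\[
|\det H_{-v}|\ge|\det H_v|+\varepsilon\,\mu_2\cdots\mu_d .
\]
Together with $\mathcal E_v\subseteq\mathcal E_{-v}$, this proves the first claim.

For the second claim, take $u=0$ and $u'\to\infty$ in \eqref{eq:Morse}. This gives
\[
\int_0^\infty D(v)\,dv=m_R(0)+O(1/R).
\]
The right-hand side tends to $c_{NS}(W)/2$, which is positive by \cite[Theorem 1.2c]{Wi}. By the Cauchy--Schwarz inequality,
\[
D(v)\le\varphi(v)\,g(v)^{1/2}\,\E[\|H_v\|^{d+1}]^{1/2}.
\]
Since $g$ is non-increasing and $g(0)\le C$, it follows that $\int_0^\infty D\le Cv_1+Cg(v_1)^{1/2}$ for every $v_1>0$. Choose $v_1$ so that $Cv_1\le c_{NS}(W)/4$. Then $g(v_1)$ is bounded below by a positive constant for all large $R$.
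\end{proof}

\subsection{Proof of Theorem \ref{thm:max}b}

\begin{proof}
By \eqref{eq:Morse}, \eqref{eq:MD} and Lemma~\ref{lem:saddle}, there exists $c_2>0$ such that, for all $u\ge0$ and all large $R$,
\begin{align*}
m_R(u)+m_R(-u)-2m_R(0)&=\int_0^u\big(D(-v)-D(v)-M(-v)\big)\,dv+O(1/R)\\
&\ge c_2\min(u,v_1)^2-Cu^{d+1}-C/R .
\end{align*}
Substituting this into \eqref{eq:cs}, we obtain
\[
c_{NS}(W_s)-c_{NS}(W)\ge c_2\,\E[\min(\sigma|\zeta|,v_1)^2]-C\sigma^{d+1}.
\]
The right-hand side is positive for all small $\sigma>0$.

From \eqref{eq:Morse} and \eqref{eq:MD} we also have
\[
|m_R(u)-m_R(u')|\le C|u-u'|+C/R,\qquad m_R(u)\le Ce^{-u^2/4}+C/R .
\]
For the second bound, compare $u$ with $-\infty$ or $+\infty$, according to its sign. So $c_{NS}(W_s)$ is a Lipschitz function of $\sigma\in[0,\infty)$ which tends to $0$ at infinity. It therefore attains its maximum at some $0<\sigma<\infty$, that is, at some $0<s_*<1$, and this maximum exceeds $c_{NS}(W)$. Every $W_s$ belongs to $\mathcal I$, so by Theorem~\ref{thm:max}a it is the maximum over $\mathcal I$.
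\end{proof}

\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

Let $Q_j^{(d)}$ be the orthogonal polynomial of degree $j$ for the weight $(1-t^2)^{(d-2)/2}$ on $[-1,1]$, normalised by $Q_j^{(d)}(1)=1$. The covariance of $Y_j$ is $Q_j^{(d)}(\langle x,y\rangle)$. The next lemma is the spherical counterpart of Lemma~\ref{lem:Bessel}.

\begin{lemma}\label{lem:Geg}
Let $d\ge3$, and let $0\le j\le n$ be even, with $n\ge2$. Then
\[
1-Q_j^{(d)}\ge\frac{\lambda_j}{\lambda_n}\big(1-Q_n^{(d)}\big)\qquad\text{on }[-1,1].
\]
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Otherwise it suffices to compare the degrees $j$ and $j+2$. By evenness, we may do so at $t=\cos\vartheta$ with $0\le\vartheta\le\pi/2$. We use the classical identities \cite[\S4.7]{Sz}
\[
\frac{d}{dt}Q_j^{(d)}=\frac{\lambda_j}{d}\,Q_{j-1}^{(d+2)},\qquad Q_{j-1}^{(d+2)}-Q_{j+1}^{(d+2)}=c\,(1-t^2)\,Q_{j-1}^{(d+4)},
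\]
where $c=c(j,d)>0$. They give
\begin{equation}\label{eq:int}
\frac{1-Q_j^{(d)}(t)}{\lambda_j}-\frac{1-Q_{j+2}^{(d)}(t)}{\lambda_{j+2}}=\frac cd\int_0^\vartheta(\sin\phi)^{3-\alpha}\,y(\phi)\,d\phi,
\end{equation}
where $\alpha=(d+3)/2$ and $y(\phi)=(\sin\phi)^\alpha Q_{j-1}^{(d+4)}(\cos\phi)$. By \cite[(4.7.11)]{Sz},
\[
y''+qy=0,\qquad q(\phi)=(j-1+\alpha)^2-\frac{\alpha(\alpha-1)}{\sin^2\phi}.
\]
The function $q$ is increasing on $(0,\pi/2]$.

Let $0=\phi_0<\phi_1<\dots<\phi_p$ be the zeros of $y$ in $[0,\pi/2)$, and put $\phi_{p+1}=\pi/2$. Fix $1\le k\le p$, and consider
\[
y_\pm(\tau)=|y(\phi_k\pm\tau)|,\qquad0<\tau<\tau_*:=\min(\phi_{k+1}-\phi_k,\ \phi_k-\phi_{k-1}).
\]
The Wronskian $y_+'y_--y_+y_-'$ vanishes at $\tau=0$, and its derivative is
\[
\big(q(\phi_k-\tau)-q(\phi_k+\tau)\big)\,y_+y_-\le0 .
\]
So $y_+/y_-$ is non-increasing. It tends to $1$ as $\tau\downarrow0$, and hence $y_+\le y_-$. This forces $\tau_*=\phi_{k+1}-\phi_k$, since otherwise $y$ would vanish at $\phi_k+\tau_*<\phi_{k+1}$.

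As $d\ge3$, we have $\alpha\ge3$, and the weight $(\sin\phi)^{3-\alpha}$ is non-increasing. The integrals of $(\sin\phi)^{3-\alpha}|y|$ over the intervals $[\phi_k,\phi_{k+1}]$, $0\le k\le p$, therefore form a non-increasing sequence. The sign of $y$ alternates on these intervals and is positive on the first. Hence \eqref{eq:int} is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $f$ be a centred field on $\Sc^d$ with covariance $\kappa(\langle x,y\rangle)$, where $\kappa$ is a polynomial with $\kappa(1)=1$. Then $f(x)$ is independent of $\nabla f(x)$, whose covariance matrix is $\kappa'(1)I$. So two such fields satisfy $f_0\preceq f_1$ as soon as $\kappa_0\le\kappa_1$ on $[-1,1]$ and $\kappa_0'(1)=\kappa_1'(1)>0$.

In part a, Kostlan's classification \cite{Ko} (see also \cite[\S2]{FLL}) gives $\kappa=\sum_jw_jQ_j^{(d)}$. The sum runs over the even $j\le n$, with $w_j\ge0$ and $\sum w_j=1$. Thus $s=\sum_jw_j\lambda_j/\lambda_n\in(0,1]$. By Lemma~\ref{lem:Geg},
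\[
\kappa\le1-s+s\,Q_n^{(d)},
\]
and both sides have derivative $s\lambda_n/d$ at $1$. The right-hand side is the covariance of $\sqrt s\,Y_n+\sqrt{1-s}\,\zeta$, so Theorem~\ref{thm:main}b gives the first inequality. The second follows by conditioning on $\zeta$.

In part b, the inequality between the weighted arithmetic and geometric means gives $\sum_ja_jt^{2j}\ge|t|^n=t^n$ on $[-1,1]$. Both sides have derivative $n$ at $1$. Hence $P_n\preceq f$, and Theorem~\ref{thm:main}b applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R. J. Adler and J. E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem{BMM1} D. Beliaev, M. McAuley and S. Muirhead, \emph{Smoothness and monotonicity of the excursion set density of planar Gaussian fields}, Electron. J. Probab. 25 (2020).

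\bibitem{BMM2} D. Beliaev, M. McAuley and S. Muirhead, \emph{A covariance formula for the number of excursion set components of Gaussian fields and applications}, arXiv:2303.07823.

\bibitem{BMR} D. Beliaev, S. Muirhead and A. Rivera, \emph{A covariance formula for topological events of smooth Gaussian fields}, Ann. Probab. 48 (2020).

\bibitem{DS} P. Duncan and B. Schweinhart, \emph{Topological phases in the plaquette random-cluster model and Potts lattice gauge theory}, arXiv:2207.08339.

\bibitem{EG} H. Edelsbrunner and D. R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. 24 (2000).

\bibitem{FLL} Y. V. Fyodorov, A. Lerario and E. Lundberg, \emph{On the number of connected components of random algebraic hypersurfaces}, J. Geom. Phys. 95 (2015).

\bibitem{GW1} D. Gayet and J.-Y. Welschinger, \emph{Lower estimates for the expected Betti numbers of random real hypersurfaces}, J. Lond. Math. Soc. 90 (2014).

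\bibitem{GW2} D. Gayet and J.-Y. Welschinger, \emph{Betti numbers of random real hypersurfaces and determinants of random symmetric matrices}, J. Eur. Math. Soc. 18 (2016).

\bibitem{HS} Y. Hiraoka and T. Shirai, \emph{Tutte polynomials and random-cluster models in Bernoulli cell complexes}, RIMS K\^oky\^uroku Bessatsu B59 (2016).

\bibitem{Ka} J.-P. Kahane, \emph{Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens}, Israel J. Math. 55 (1986).

\bibitem{Ko} E. Kostlan, \emph{On the expected number of real roots of a system of random polynomial equations}, in Foundations of Computational Mathematics, World Scientific, 2002.

\bibitem{KW} P. Kurlberg and I. Wigman, \emph{Variation of the Nazarov--Sodin constant for random plane waves and arithmetic random waves}, Adv. Math. 330 (2018).

\bibitem{LL} A. Lerario and E. Lundberg, \emph{Statistics on Hilbert's 16th problem}, Int. Math. Res. Not. (2015).

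\bibitem{Ma} E. Makai, \emph{On a monotonic property of certain Sturm--Liouville functions}, Acta Math. Acad. Sci. Hungar. 3 (1952).

\bibitem{Mu} J. R. Munkres, \emph{Elementary Differential Topology}, Ann. of Math. Studies 54, Princeton University Press, 1966.

\bibitem{NS} F. Nazarov and M. Sodin, \emph{Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions}, J. Math. Phys. Anal. Geom. 12 (2016).

\bibitem{RV} A. Rivera and H. Vanneuville, \emph{Quasi-independence for nodal lines}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{SW} P. Sarnak and I. Wigman, \emph{Topologies of nodal sets of random band-limited functions}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{Sl} D. Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. 41 (1962).

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

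\bibitem{Wi} I. Wigman, \emph{On the expected Betti numbers of the nodal set of random fields}, arXiv:1903.00538.

\end{thebibliography}

\end{document}
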